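\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\opnorm}[1]{\lVert #1\rVert_{\mathrm{op}}}
\newcommand{\fnorm}[1]{\lVert #1\rVert_{F}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\intK}{K^{\circ}}
\newcommand{\Ot}{\widetilde{O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Dikin Walks with Adaptive Crumbs:\\ Dimension-Linear Mixing on Polytopes and Spectrahedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

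\begin{document}
\maketitle

\begin{abstract}
We study sampling from a density proportional to $e^{-f}$, with $f$ convex and $L$-Lipschitz, on a polytope with $n$ inequalities or a spectrahedron with $n\times n$ blocks in $\R^d$. Song and Zhang showed that Metropolis-adjusted Dikin walks mix from a warm start in $\Ot(d^2+dL^2R^2)$ steps on polytopes and in $\Ot(\psi nd+dL^2R^2)$ steps on spectrahedra, where $R$ is the radius of the body and $\psi n\ge d$. We give a variant that mixes in $\Ot(d+L^2\opnorm{\Sigma})$ steps on both, where $\Sigma\preceq R^2I$ is the covariance of the target. The walk builds its metric from noisy copies of the current point, so that no change of metric enters the Metropolis ratio. A step takes one evaluation of $f$ and polylogarithmically many leverage computations. On spectrahedra the term $d$ is optimal, up to logarithms, among reversible walks with local moves. Without a warm start, we use $\Ot(d^{3/2}+\sqrt d\,L^2R^2)$ steps in general and $\Ot(\min\{\sqrt{nd},d^{3/2}\})$ steps for the uniform distribution on a polytope. The latter improves the $\Ot(n)$ bound of Gu, Shi, Tian, and Yang.
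\end{abstract}

\tableofcontents

\section{Introduction}

When a convex body is given by explicit constraints, a random walk can use them to shape its steps. The Dikin walk of Kannan and Narayanan~\cite{kn12} does so with a Gaussian proposal whose covariance is the inverse Hessian of a barrier. Weighted barriers~\cite{cdwy18,llv20,kv24,k26} gradually removed the dependence on the number $n$ of constraints, and in 2026 three works reached $\Ot(d^2)$ steps on polytopes in $\R^d$~\cite{sz26,ck26,lu26}. Among them, Song and Zhang~\cite{sz26} also treat Lipschitz potentials and general spectrahedra, although their spectrahedral bound is polynomial in the matrix size.

The two factors of $d$ in this bound have different sources. One comes from isoperimetry. The other comes from the Metropolis filter: the metrics at the two ends of a step differ, and to keep the acceptance ratio bounded the proposal covariance is divided by $d$. Gu, Shi, Tian, and Yang~\cite{gsty26} recently avoided the second loss for the logarithmic barrier and sampled uniformly from a polytope in $\Ot(n)$ iterations. Their method needs a barrier that is a log-Laplace transform, and they point out that the Lee--Sidford barrier is not one. This leaves a natural question.
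\begin{center}
\emph{Can one walk take full-size steps and be insensitive to the number of constraints?}
\end{center}

We show that it can, even on spectrahedra. The idea is never to evaluate the metric at the current point. The walk makes a short sequence of noisy observations of that point, which we call crumbs following Neal~\cite{neal03}, and each metric is computed from earlier crumbs only. The likelihood of the crumbs is then exactly Gaussian in the current point, whatever rule produced the metrics. In particular, the weights need not be smooth or even continuous.

\subsection{Our results}

Throughout, $K=\{x\in\R^d:A_0+\sum_ix_iA_i\succeq0\}$ is a strictly feasible spectrahedron with $n\times n$ blocks. Polytopes with $n$ inequalities are the diagonal case. We are given a point $x_\circ$ with $B_2(x_\circ,r)\subseteq K\subseteq B_2(0,R)$. The target is
\[
\pi\propto e^{-f(x)-\theta^\top x}\,\mathbf 1_K(x),
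\]
where $f$ is convex and $L$-Lipschitz and $\theta\in\R^d$ is known. We write $\Sigma$ for its covariance, so that $\opnorm\Sigma\le R^2$. The notation $\Ot$ hides polylogarithmic factors in $n$, $d$, $R/r$, $2+(L+\norm\theta_2)R$, and $w/\delta$.

\begin{theorem}[Warm start, informal version of Theorem~\ref{thm:main}]\label{thm:intro-warm}
On every polytope and every spectrahedron, the walk of Definition~\ref{def:walk} is reversible with respect to $\pi$. From a $w$-warm start it comes within total-variation distance $\delta$ of $\pi$ after
\[
\Ot(d+L^2\opnorm\Sigma)
\]
steps. A step uses one new value of $f$, and it costs $\Ot(nd^{\omega-1})$ arithmetic operations on a polytope and $\Ot(dn^\omega+n^2d^{\omega-1})$ on a spectrahedron.
\end{theorem}

The bounds of~\cite[Theorems~1.1 and~1.2]{sz26} are $\Ot(d^2+dL^2R^2)$ for polytopes and $\Ot(\psi nd+dL^2R^2)$ for spectrahedra, where the leverage parameter $\psi$ satisfies $\psi n\ge d$. Theorem~\ref{thm:intro-warm} gains a factor of at least $d$ in every term, and it removes the polynomial dependence on $n$ and $\psi$. The cost of a step is, up to logarithms, that of an exact barrier Hessian. For uniform and exponential targets the bound is $\Ot(d)$.

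Two qualifications are needed. Our chain is not the one analyzed in~\cite{sz26}, since its proposal has a random center and a random metric. Also, our bound has more logarithmic factors. It is cubic rather than linear in $\log(w/\delta)$, and it involves $\log(R/r)$ unless $x_\circ$ is close to the analytic center. The next theorem makes the dependence on $w$ unimportant, because it beats the warm-start bounds of~\cite{sz26} with no warm start.

\begin{theorem}[Cold start, informal version of Theorem~\ref{thm:cold}]\label{thm:intro-cold}
Given only $x_\circ$, one can sample from $\pi$ to total-variation error $\delta$ in $\Ot(d^{3/2}+\sqrt d\,L^2R^2)$ steps. For the uniform distribution on a polytope, $\Ot(\min\{\sqrt{nd},\,d^{3/2}\})$ steps suffice.
\end{theorem}

The second bound matches the $\Ot(n)$ iterations of~\cite{gsty26} when $n=\Ot(d)$ and is smaller otherwise. Up to logarithms, the cost per iteration is the same.

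Finally, the term $d$ in Theorem~\ref{thm:intro-warm} cannot be improved by a better metric. Call a chain local if, apart from rare exceptions, a move from $x$ stays in a bounded dilate of $K\cap(2x-K)$. Dikin walks are local, and so is ours.

\begin{theorem}[Lower bound, informal version of Theorem~\ref{thm:lower}]\label{thm:intro-lower}
There is a spectrahedron with $n=d+1$ on which every local reversible chain for the uniform target needs $\Omega(d)$ steps from some $2$-warm start.
\end{theorem}

We do not prove a cold-start bound of $\Ot(d)$ when $n\gg d$. We also do not know whether the lower bound holds for polytopes with polynomially many facets, and we make no optimality claim for the term $L^2\opnorm\Sigma$.

\subsection{Related work}

Table~\ref{tab} lists the closest bounds.

\begin{table}[ht]
\caption{Iteration counts, with logarithmic factors omitted. The cold-start entries for earlier work are as tabulated in~\cite{gsty26}. The bound of~\cite{gkv24} assumes exact Hamiltonian dynamics.}\label{tab}
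\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Reference & Target & Start & Iterations\\
\midrule
\multicolumn{4}{@{}l}{\textbf{(a) Polytopes}}\\
\cite{kn12} & Uniform & warm & $nd$\\
\cite{mv23} & Lipschitz & warm & $nd+dL^2R^2$\\
\cite{ck26,lu26} & Exponential & warm & $d^2$\\
\cite{sz26} & Lipschitz & warm & $d^2+dL^2R^2$\\
Theorem~\ref{thm:intro-warm} & Lipschitz & warm & $d+L^2\opnorm\Sigma$\\
\cite{gkv24} & Uniform & cold & $n^{1/3}d^{4/3}$\\
\cite{k26} & Uniform & cold & $d^{41/16}$\\
\cite{gsty26} & Uniform & cold & $n$\\
Theorem~\ref{thm:intro-cold} & Uniform & cold & $\min\{\sqrt{nd},d^{3/2}\}$\\
\midrule
\multicolumn{4}{@{}l}{\textbf{(b) Spectrahedra}}\\
\cite{n16} & Uniform & warm & $nd^2$\\
\cite{sz26} & Lipschitz & warm & $\psi nd+dL^2R^2$\\
Theorem~\ref{thm:intro-warm} & Lipschitz & warm & $d+L^2\opnorm\Sigma$\\
Theorem~\ref{thm:intro-cold} & Lipschitz & cold & $d^{3/2}+\sqrt d\,L^2R^2$\\
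\bottomrule
\end{tabular}
\end{table}

Several of our ingredients are borrowed. Gaussian crumbs with adaptively chosen covariances, and the reason they preserve reversibility, come from slice sampling~\cite{neal03,tn10}. One can also view our step as a proximal sampler~\cite{lst21} driven by stochastic localization with a control~\cite{eld13}. For the proximal sampler it is known that Lipschitz potentials allow a dimension-free step size~\cite{fyc23}. The comparison with an ideal Gibbs sampler on average over an auxiliary variable appears in~\cite{gsty26}, and acceptance bounds that hold only with high probability appear in~\cite{ck26}.

Our weights come from a matrix version of the John-ellipsoid iteration of Cohen, Cousins, Lee, and Yang~\cite{ccly19}, applied to the leverage operator of~\cite{sz26}. Song and R.~Zhang~\cite{sz26b} recently built a matrix Lee--Sidford barrier for optimization from related inscribed ellipsoids. We do not use it. Jiang and Chen~\cite{jc25} proved isoperimetric inequalities that mix cross-ratio and Euclidean distances. Ours uses Klartag's guiding function~\cite{kla17} to pass from a Poincar\'e inequality to short needles. Cooling along a barrier follows~\cite{kv24,gsty26}.

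What is new here is the rule that chooses the crumb metrics, together with the proof that the resulting Gaussian fits inside $K$ while the crumbs reveal little about the current point.

\paragraph{Organization.}
Section~\ref{sec:overview} sketches the proofs and Section~\ref{sec:prelim} fixes notation and quoted results. Sections~\ref{sec:warm}, \ref{sec:cold}, and~\ref{sec:lower} prove the three theorems in order. Appendix~\ref{sec:cost} counts arithmetic operations.

\section{Technical overview}\label{sec:overview}

\subsection{Proof overview for Theorem~\ref{thm:intro-warm}}

\paragraph{Tracking the slack.}
Let $x$ be the current point and $S(x)$ its slack matrix. The walk maintains an upper estimate $U\succeq S(x)$ that depends only on the crumbs. From $U$ it computes a John-type metric whose Gaussian perturbs the slack by at most $U/8$. It draws a crumb $z$ from this Gaussian centered at $x$, and replaces $U$ by $S(z)+U/4$. The excess of $U$ over a constant multiple of $S(x)$ decays geometrically, so logarithmically many crumbs locate the slack within a factor of two.

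\paragraph{Acceptance.}
The proposal is the Gaussian posterior of $x$ given the crumbs, computed as if there were no constraints. Its mean is an adaptive least-squares estimate, which may be badly biased, and we do not try to bound it directly. Instead we note that the true posterior lies mostly at distance one from the boundary, in the posterior metric. By Gaussian isoperimetry this is impossible unless the unconstrained posterior also has most of its mass in $K$.

\paragraph{From information to mixing.}
The weights have total mass $O(d)$, and $U\succeq S(x)$ throughout. Hence the crumbs cannot distinguish two points whose slacks agree to relative error $1/\Ot(\sqrt d)$. Isoperimetry turns this into conductance $1/\Ot(\sqrt d)$. A needle decomposition lets us add the Euclidean term at an additive cost of $L^2\opnorm\Sigma$.

\subsection{Proof overview for Theorem~\ref{thm:intro-cold}}

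We cool along the densities $e^{-\beta\phi}$, where $\phi$ is the log-det barrier, and for this reason the main theorem allows a barrier term in the potential. Halving $\beta$ takes $O(\min\{\sqrt d,\sqrt{1+n\beta}\})$ phases. Each phase takes $\Ot(d)$ steps with the John-type metric. On a polytope it also takes $\Ot(1/\beta+\sqrt d)$ steps with the log-barrier metric. The worst case is $\beta=1/d$, where the product is $\sqrt{nd}$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

The letters $c,C$ denote positive universal constants. Put $\cA(u)=\sum_iu_iA_i$, $S(x)=A_0+\cA(x)$, and $S_\circ=S(x_\circ)$. We have $S\succ0$ on the interior $\intK$, and $\cA$ is injective because $K$ is bounded. For $U\succ0$ define
\[
\cA_U(u)=U^{-1/2}\cA(u)U^{-1/2},\qquad u^\top H_Uv=\tr[\cA_U(u)\cA_U(v)].
\]
The barrier $\phi=-\log\det S$ has Hessian $H(x)=H_{S(x)}$. We write $\norm u_G^2=u^\top Gu$ and
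\[
|u|_x=\opnorm{\cA_{S(x)}(u)}.
\]
Thus $|u|_x\le1$ exactly when both $x+u$ and $x-u$ lie in $K$. If $U\succeq U'\succ0$, then $\cA_U(u)=M^\top\cA_{U'}(u)M$ for the contraction $M=U'^{1/2}U^{-1/2}$. Therefore
\begin{equation}\label{eq:mono}
U\succeq U'\quad\Longrightarrow\quad\opnorm{\cA_U(u)}\le\opnorm{\cA_{U'}(u)}\ \text{ and }\ H_U\preceq H_{U'}.
\end{equation}

We fix $\chi\ge1$ with $S(x)\preceq\chi S_\circ$ on $K$. One may take $\chi=1+2R/r$, since $x_\circ-\frac r{2R}(x-x_\circ)\in K$ for all $x\in K$. We call a law $\mu$ \emph{$w$-warm} if $\int(d\mu/d\pi)^2\,d\pi\le w$. This is implied by the usual condition $d\mu/d\pi\le w$.

\subsection{The leverage operator of a metric}

For a $d\times d$ matrix $G\succ0$, let
\[
\Psi_U(G)=\sum_{i=1}^d\cA_U(G^{-1/2}e_i)^2.
\]
If $B(v)$ is the $d\times n$ matrix with rows $(\cA_U(e_i)v)^\top$, then
\begin{equation}\label{eq:psi}
v^\top\Psi_U(G)v=\tr[B(v)^\top G^{-1}B(v)]=\sup_Y\big\{2\tr[Y^\top B(v)]-\tr[Y^\top GY]\big\}.
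\end{equation}
This expression is decreasing in $G$ and jointly convex in $(v,G)$. Since $\cA_U(u)v=B(v)^\top u$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:dikin}
\opnorm{\cA_U(u)}^2\le\norm u_G^2\,\opnorm{\Psi_U(G)}.
\end{equation}

\begin{definition}[Admissible metrics]
A measurable rule $U\mapsto g_U\succ0$ is \emph{$(a,b)$-admissible} if, for all $U\succ0$ and $u\in\R^d$,
\[
\Psi_U(g_U)\preceq I,\qquad\norm u_{g_U}^2\le a\opnorm{\cA_U(u)}^2+b\fnorm{\cA_U(u)}^2.
\]
For polytopes we require this only for diagonal $U$.
\end{definition}

On a polytope, $\Psi_U(H_U)$ is the diagonal matrix of leverage scores, so $g_U=H_U$ is $(0,1)$-admissible. Lemma~\ref{lem:weights} below gives a $(6d,0)$-admissible rule for every spectrahedron.

\subsection{Analytic and geometric inputs}

Besides standard inequalities (Pinsker, Pr\'ekopa, Golden--Thompson, Brascamp--Lieb), we use the following results.

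\begin{lemma}[Gaussian inequalities]\label{lem:gauss}
Let $\xi$ be a standard Gaussian vector with law $\gamma$.
\begin{enumerate}[label=(\roman*)]
\item \textup{\cite[Theorem~4.1.1]{t15}} For symmetric $n\times n$ matrices with $\sum_iB_i^2\preceq\sigma^2I$, we have $\Pr[\opnorm{\sum_i\xi_iB_i}\ge t]\le2ne^{-t^2/2\sigma^2}$.
\item \textup{\cite{l01}} If $Y$ is $\sigma$-Lipschitz and $\E Y(\xi)=0$, then $\E e^{tY(\xi)}\le e^{t^2\sigma^2/2}$ for all $t$.
\item \textup{\cite{bl96}} Let $\nu\propto e^{-V}\gamma$ be a probability measure with $V$ convex, and let $\Phi_{\mathrm N}$ be the standard normal distribution function. If $\nu(A)=\Phi_{\mathrm N}(t)$, then the closed $1$-neighborhood of $A$ has measure at least $\Phi_{\mathrm N}(t+1)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Log-concave measures]\label{lem:lc}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item \textup{\cite{kla23}} If $\pi$ is log-concave on $\R^d$ with covariance $\Sigma$ and $u$ is $1$-Lipschitz, then $\Var_\pi u\le C\log(2d)\opnorm\Sigma$.
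\item \textup{\cite{bob99}} A log-concave density $p$ on $\R$ with distribution function $F$ and variance $\sigma^2$ satisfies $\min\{F,1-F\}\le\sqrt3\,\sigma p$ in the interior of its support.
\item \textup{(\cite[Theorem~2.5]{lv07}, for the uniform measure on an interval.)} Let $(0,1)=E_1\cup E_2\cup E_3$ be a measurable partition with $|\log\frac q{1-q}-\log\frac{q'}{1-q'}|\ge\alpha$ for all $q\in E_1$ and $q'\in E_2$. Then $|E_3|\ge\alpha|E_1||E_2|$.
\end{enumerate}
\end{lemma}

In (iii), the cross ratio of $q$ and $q'$ is $e^t-1\ge t$, where $t$ is the displayed difference. The recent proofs of the KLS conjecture (see~\cite{bkl26}) remove the logarithm in (i), but we do not need this.

\begin{lemma}[{Needles with a guiding function; \cite[Theorems~1.2 and~1.5]{kla17}}]\label{lem:needles}
Let $h$ be integrable on $\intK$ with $\int h\,dx=0$. There are a $1$-Lipschitz function $u$, a partition of $\intK$ into segments and points $I$, and a disintegration of Lebesgue measure into measures $\mu_I$ on $I$, such that the following holds for almost every $I$. We have $\int h\,d\mu_I=0$, the function $u$ is an isometry on $I$, and $\mu_I$ has a log-concave density unless $I$ is a point.
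\end{lemma}

\begin{lemma}[{$s$-conductance; \cite{ls93}}]\label{lem:scond}
Let $P$ be a lazy chain that is reversible with respect to an atomless measure $\pi$, and let $\mathcal Q(A)=\int_AP_x(A^c)\,\pi(dx)$. Suppose that $0<s<1/2$ and that $\mathcal Q(A)\ge\eta(\pi(A)-s)$ whenever $s<\pi(A)\le1/2$. Then
\[
\dtv(\mu P^t,\pi)\le h_s+\frac{h_s}s\Big(1-\frac{\eta^2}2\Big)^t,\qquad h_s=\sup_{\pi(A)\le s}|\mu(A)-\pi(A)|.
\]
\end{lemma}

\section{Proof of Theorem~\ref{thm:intro-warm}}\label{sec:warm}

\subsection{The walk and the main theorem}

In this section the target is $\pi\propto e^{-V}\mathbf 1_{\intK}$, where
\[
V(x)=f(x)+\theta^\top x+\beta\phi(x),\qquad\beta\ge0.
\]
The barrier term is needed only in Section~\ref{sec:cold}. We let $\Sigma$ be the covariance of $\pi$, and we fix $\Delta\ge V(x_\circ)-\inf V$, an $(a,b)$-admissible rule $g$, and a positive integer $\kappa$. If $b>0$ we assume $\beta>0$, and if $b=0$ we read $b/\beta$ as $0$.

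\begin{definition}[Dikin walk with crumbs]\label{def:walk}
At $x\in\intK$, stay put with probability $1/2$. Otherwise do the following.
\begin{enumerate}
\item Set $U_1=\chi S_\circ$. For $j=1,\dots,\kappa$, let
\[
\Lambda_j=\kappa\big(g_{U_j}+\beta\sqrt d\,H_{U_j}+L^2I\big)
\]
and draw $z_j\sim N(x,\Lambda_j^{-1})$. Set $U_{j+1}=S(z_j)+U_j/4$ if this matrix is positive definite, and $U_{j+1}=U_j$ if not. Write $\tau=(z_1,\dots,z_\kappa)$.
\item Let $\zeta=\theta+\beta\nabla\phi(z_\kappa)$ if $z_\kappa\in\intK$, and $\zeta=\theta$ if not. Put
\[
\Lambda=\sum_j\Lambda_j,\qquad\gamma_\tau=N\Big(\Lambda^{-1}\big(\textstyle\sum_j\Lambda_jz_j-\zeta\big),\ \Lambda^{-1}\Big),\qquad V_\tau(y)=V(y)-\zeta^\top y.
\]
\item Draw $y\sim\gamma_\tau$. If $y\in\intK$, move to $y$ with probability $\min\{1,e^{V_\tau(x)-V_\tau(y)}\}$. Otherwise stay at $x$.
\end{enumerate}
\end{definition}

When $\beta=0$, the acceptance probability of a feasible proposal is simply $\min\{1,e^{f(x)-f(y)}\}$.

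\begin{theorem}[Formal version of Theorem~\ref{thm:intro-warm}]\label{thm:main}
Let $w\ge1$, $0<\delta\le1/2$, and
\[
N\ge a+\frac b\beta+\sqrt d+L^2\opnorm\Sigma,\qquad\kappa=\Big\lceil C_0\log\frac{2ndN\chi(1+\Delta)w}\delta\Big\rceil,
\]
where $C_0$ is a sufficiently large universal constant. The kernel $P$ of Definition~\ref{def:walk} is reversible with respect to $\pi$, and every $w$-warm law $\mu$ satisfies
\[
\dtv(\mu P^t,\pi)\le\delta\qquad\text{for all}\qquad t\ge CN\kappa^2\log(2d)\log(w/\delta).
\]
In particular, for $\beta=0$ and the rule of Lemma~\ref{lem:weights}, we may take $N=7d+L^2\opnorm\Sigma$ and $\Delta=2(L+\norm\theta_2)R$.
\end{theorem}

\begin{proof}
Reversibility is Lemma~\ref{lem:flow}. By Lemma~\ref{lem:conductance}, every set with $\pi(A)\le1/2$ satisfies $\mathcal Q(A)\ge\eta\,\pi(A)-\varepsilon_1$, where
\[
\eta=\frac c{\kappa\sqrt{N\log(2d)}},\qquad\varepsilon_1\le C\kappa\big(n+\chi(d+\Delta)\big)e^{-c\kappa}.
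\]
Put $s=\delta^2/(4w)$. For large $C_0$ we have $\varepsilon_1\le\eta s$, so Lemma~\ref{lem:scond} applies. By Cauchy--Schwarz, $h_s\le\sqrt{ws}=\delta/2$. Hence the distance after $t$ steps is at most $\delta/2+(2w/\delta)e^{-t\eta^2/2}$, which proves the claim.
\end{proof}

In the rest of the section, $N$ and $\kappa$ are as in the theorem.

\subsection{Matrix weights}

\begin{lemma}[A John-type metric]\label{lem:weights}
Fix $U\succ0$, and let $T=\lceil\log(2n)\rceil$ and $W_0=\frac dnI$. For $t=0,\dots,T-1$, define
\[
u^\top G_tv=\tr[W_t\cA_U(u)\cA_U(v)],\qquad M_t=\tfrac12\big(I+\Psi_U(G_t)\big),\qquad W_{t+1}=\exp(\log W_t+\log M_t).
\]
The rule $g_U=\frac6T\sum_{t<T}G_t$ is $(6d,0)$-admissible.
\end{lemma}

\begin{proof}
Each $G_t$ is symmetric, and it is positive definite because $W_t\succ0$ and $\cA$ is injective. By definition, $\tr[W_t\Psi_U(G_t)]=\sum_i\norm{G_t^{-1/2}e_i}_{G_t}^2=d$. The Golden--Thompson inequality gives
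\[
\tr W_{t+1}\le\tr[W_tM_t]=\tfrac12(\tr W_t+d),
\]
so $\tr W_t\le d$ for every $t$. This proves $\norm u_{g_U}^2\le6d\opnorm{\cA_U(u)}^2$. It also shows that
\[
\sum_{t<T}\log M_t=\log W_T-\log W_0\preceq(\log n)I.
\]
Let $Q=(\frac1T\sum_tM_t^{-1})^{-1}$. For a unit vector $v$, two applications of Jensen's inequality give
\[
v^\top Q^{-1}v\ge\frac1T\sum_t\exp\big(-v^\top(\log M_t)v\big)\ge n^{-1/T}\ge e^{-1},
\]
and so $Q\preceq eI$. The vectors $v_t=M_t^{-1}Qv$ have average $v$. By the joint convexity of Eq.~\eqref{eq:psi},
\[
v^\top\Psi_U\Big(\frac1T\sum_tG_t\Big)v\le\frac1T\sum_tv_t^\top\Psi_U(G_t)v_t\le\frac2T\sum_tv_t^\top M_tv_t=2v^\top Qv\le2e.
\]
Since $2e<6$, we conclude that $\Psi_U(g_U)\preceq I$.
\end{proof}

\subsection{The posterior and the stationary flow}

Let $p_x$ be the density of the transcript $\tau$ when the current point is $x$. When we write $(X,\tau)$, we mean that $X\sim\pi$ and $\tau\sim p_X$. We denote the conditional law of $X$ given $\tau$ by $\pi_\tau$, and we put $r_\tau=d\pi_\tau/d\gamma_\tau$.

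\begin{lemma}[Flow identity]\label{lem:flow}
We have $\pi_\tau\propto e^{-V_\tau}\mathbf 1_{\intK}\gamma_\tau$. The walk is reversible with respect to $\pi$, and
\[
\mathcal Q(A)=\frac12\,\E_\tau\int_A\int_{A^c}\frac{\pi_\tau(dy)\,\pi_\tau(dx)}{\max\{r_\tau(x),r_\tau(y)\}}.
\]
\end{lemma}

\begin{proof}
The matrix $\Lambda_j$ is a function of $z_1,\dots,z_{j-1}$ alone. Hence, for fixed $\tau$ and as a function of $x$,
\[
p_x(\tau)\propto\exp\Big(-\frac12\sum_j\norm{z_j-x}_{\Lambda_j}^2\Big)\propto e^{\zeta^\top x}\gamma_\tau(x).
\]
Multiplying by $e^{-V(x)}$ gives the first claim. The acceptance probability is therefore $\min\{1,r_\tau(y)/r_\tau(x)\}$. Given $\tau$, the accepted flow from $x$ to $y$ is
\[
\pi_\tau(dx)\,\gamma_\tau(dy)\min\Big\{1,\frac{r_\tau(y)}{r_\tau(x)}\Big\}=\frac{\pi_\tau(dx)\,\pi_\tau(dy)}{\max\{r_\tau(x),r_\tau(y)\}},
\]
which is symmetric. Averaging over $\tau$ and including laziness finishes the proof.
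\end{proof}

\subsection{Tracking the slack}

Put $\varepsilon=\frac52\chi(3/8)^{\kappa-1}$. For $x\in\intK$, let $\mathcal E_x$ be the set of transcripts such that
\[
\opnorm{\cA_{U_j}(z_j-x)}\le\tfrac18\quad(1\le j\le\kappa),\qquad\norm{z_\kappa-x}_{\Lambda_\kappa}\le\sqrt{\kappa d}.
\]

\begin{lemma}[Tracking]\label{lem:track}
We have $p_x(\mathcal E_x^c)\le3n\kappa e^{-\kappa/128}$. On $\mathcal E_x$, we have $U_j\succeq S(x)$ for every $j$. If in addition $S(x)\succeq\varepsilon S_\circ$, then $U_\kappa\preceq2S(x)$.
\end{lemma}

\begin{proof}
Condition on the first $j-1$ crumbs. Then $\cA_{U_j}(z_j-x)$ is a Gaussian matrix series with variance $\Psi_{U_j}(\Lambda_j)\preceq I/\kappa$. By Lemma~\ref{lem:gauss}(i), its norm exceeds $1/8$ with probability at most $2ne^{-\kappa/128}$. The last condition concerns the length of a standard Gaussian vector and fails with probability at most $e^{-\kappa/8}$. A union bound gives the first claim.

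On $\mathcal E_x$ we have $-U_j/8\preceq S(z_j)-S(x)\preceq U_j/8$. Hence $S(z_j)+U_j/4$ is positive definite, and
\[
S(x)+\tfrac18U_j\preceq U_{j+1}\preceq S(x)+\tfrac38U_j.
\]
Together with $U_1\succeq S(x)$, the left inequality proves the second claim. Iterating the right inequality gives $U_\kappa\preceq\frac85S(x)+\frac25\varepsilon S_\circ$, which proves the third.
\end{proof}

\begin{lemma}[Typical slack]\label{lem:slack}
For $0<t<1$, we have $\pi\{x:S(x)\not\succeq tS_\circ\}\le t(d+\Delta)$.
\end{lemma}

\begin{proof}
On $K_t=(1-t)K+tx_\circ$ we have $S\succeq tS_\circ$. By convexity, $V((1-t)x+tx_\circ)\le V(x)+t\Delta$. A change of variables gives $\pi(K_t)\ge(1-t)^de^{-t\Delta}\ge1-t(d+\Delta)$.
\end{proof}

Call a pair $(x,\tau)$ \emph{good} if $\tau\in\mathcal E_x$ and $U_\kappa\preceq2S(x)$. By the last two lemmas, $(X,\tau)$ is good except with probability
\begin{equation}\label{eq:eps0}
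\varepsilon_0:=3n\kappa e^{-\kappa/128}+\varepsilon(d+\Delta).
\end{equation}

\subsection{The acceptance bound}

\begin{lemma}[The proposal covers the posterior]\label{lem:accept}
We have
\[
\Pr[r_\tau(X)>2e]\le\varepsilon_1:=3\varepsilon_0+6e^{-\kappa/2200}.
\]
\end{lemma}

\begin{proof}
If $S(z_\kappa)\succeq U_\kappa/4$, define the compact convex set
\[
\cB=\{y:S(y)\succeq U_\kappa/4,\ \norm{y-z_\kappa}_{\Lambda_\kappa}\le2\sqrt{\kappa d}\}\subset\intK.
\]
Otherwise let $\cB=\emptyset$. Let $\cB^-$ be the set of points $y$ such that $y+u\in\cB$ whenever $\norm u_\Lambda\le1$. Both sets depend only on $\tau$.

\emph{The posterior lies deep inside $\cB$.} Let $(x,\tau)$ be good. Then $S(x)\succeq U_\kappa/2$ and $S(z_\kappa)\succeq\frac38U_\kappa$. If $\norm u_\Lambda\le1$, then $\norm u_{\Lambda_\kappa}\le1$, and Eq.~\eqref{eq:dikin} gives $\opnorm{\cA_{U_\kappa}(u)}\le\kappa^{-1/2}\le1/4$. Thus $x\in\cB^-$, and so $\Pr[X\notin\cB^-]\le\varepsilon_0$. Call $\tau$ \emph{regular} if $\pi_\tau(\cB^-)\ge1/2$. By Markov's inequality, $\tau$ is regular except with probability $2\varepsilon_0$. Fix a regular $\tau$ from now on.

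\emph{The residual potential is nearly flat on $\cB$.} Since $z_\kappa\in\cB$, we have $V_\tau(y)=f(y)+\beta(\phi(y)-\nabla\phi(z_\kappa)^\top y)$. By Eq.~\eqref{eq:mono}, every $y\in\cB$ satisfies
\[
\beta H(y)\preceq16\beta H_{U_\kappa}\preceq\frac{16}{\kappa\sqrt d}\,\Lambda_\kappa.
\]
Integrating along the segment from $z_\kappa$ to $y$ and using $\Lambda\succeq\Lambda_\kappa$, we get
\[
\beta\norm{\nabla\phi(y)-\nabla\phi(z_\kappa)}_{\Lambda^{-1}}\le\frac{16}{\kappa\sqrt d}\cdot2\sqrt{\kappa d}=\frac{32}{\sqrt\kappa}.
\]
Also $\Lambda\succeq\kappa L^2I$. Hence $V_\tau$ is $\sigma$-Lipschitz on $\cB$ in the norm $\norm\cdot_\Lambda$, with $\sigma=33/\sqrt\kappa\le1$. The function
\[
\widetilde V(y)=\inf_{v\in\cB}\{V_\tau(v)+\sigma\norm{y-v}_\Lambda\}
\]
is a convex $\sigma$-Lipschitz extension of $V_\tau|_{\cB}$ to $\R^d$.

\emph{The unconstrained posterior gives $\cB$ half its mass.} Let $\nu\propto e^{-\widetilde V}\gamma_\tau$. On $\cB$ the measures $\nu$ and $\pi_\tau$ are proportional, so $\nu(\cB^-)\ge\nu(\cB)/2>0$. Suppose that $\nu(\cB)=\Phi_{\mathrm N}(t)$ with $t\le0$. Lemma~\ref{lem:gauss}(iii), applied in the norm $\norm\cdot_\Lambda$, gives $\nu(\cB^-)\le\Phi_{\mathrm N}(t-1)$. Since $\Phi_{\mathrm N}$ is log-concave,
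\[
\frac{\nu(\cB^-)}{\nu(\cB)}\le\frac{\Phi_{\mathrm N}(t-1)}{\Phi_{\mathrm N}(t)}\le\frac{\Phi_{\mathrm N}(-1)}{\Phi_{\mathrm N}(0)}<\frac13,
\]
a contradiction. Therefore $\nu(\cB)>1/2$.

\emph{The density ratio.} Put $\bar V=\int\widetilde V\,d\gamma_\tau$ and $Y=\bar V-\widetilde V$. By the previous step and Jensen's inequality,
\[
\int_{\intK}e^{-V_\tau}\,d\gamma_\tau\ge\int_{\cB}e^{-\widetilde V}\,d\gamma_\tau\ge\frac12\int e^{-\widetilde V}\,d\gamma_\tau\ge\frac12e^{-\bar V}.
\]
Thus $r_\tau\le2e^Y$ on $\cB$. Lemma~\ref{lem:gauss}(ii) with $t=\sigma^{-2}\ge1$ now gives
\[
\pi_\tau(\cB\cap\{r_\tau>2e\})\le2\int_{Y>1}e^Y\,d\gamma_\tau\le2e^{1-t}\int e^{tY}\,d\gamma_\tau\le2e^{1-1/(2\sigma^2)}\le6e^{-\kappa/2200}.
\]
Adding the probabilities that $X\notin\cB$ and that $\tau$ is not regular proves the lemma.
\end{proof}

\subsection{From acceptance to mixing}

We measure displacements at $x\in\intK$ in the norm
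\[
\rho_x(u)=\max\Big\{|u|_x,\ \sqrt\beta\,\norm u_{H(x)},\ \norm u_2/\opnorm\Sigma^{1/2}\Big\}.
\]

\begin{lemma}[Transcript overlap]\label{lem:overlap}
If $x,x'\in\intK$ and $\rho_x(x'-x)\le\rho_0:=1/(2\kappa\sqrt N)$, then $\dtv(p_x,p_{x'})\le3/8$.
\end{lemma}

\begin{proof}
Let $u=x'-x$. Whenever $U_j\succeq S(x)$, admissibility and Eq.~\eqref{eq:mono} give
\[
\norm u_{\Lambda_j}^2\le\kappa\big(a|u|_x^2+(b+\beta\sqrt d)\norm u_{H(x)}^2+L^2\norm u_2^2\big)\le\kappa N\rho_0^2.
\]
Let $\widetilde p$ be the law of a transcript whose $j$-th crumb is centered at $x'$ if $U_j\succeq S(x)$ and at $x$ otherwise. By the chain rule,
\[
D_{\mathrm{KL}}(p_x\Vert\widetilde p)=\frac12\,\E_{p_x}\sum_j\mathbf 1\{U_j\succeq S(x)\}\norm u_{\Lambda_j}^2\le\frac12\kappa^2N\rho_0^2=\frac18.
\]
Pinsker's inequality yields $\dtv(p_x,\widetilde p)\le1/4$. By Lemma~\ref{lem:track}, the densities $\widetilde p$ and $p_{x'}$ agree on $\mathcal E_x$, and $p_x(\mathcal E_x^c)\le1/8$. Hence $\int(p_x-p_{x'})_+\le1/4+1/8$.
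\end{proof}

The next lemma allows us to treat the three parts of $\rho_x$ by one argument.

\begin{lemma}[Tails from curvature]\label{lem:tail}
Let $p$ be a log-concave density on $\R$ with distribution function $F$, and let $t$ be interior to its support. If $h>0$ and $p(t-h)p(t+h)\le e^{-1}p(t)^2$, then $\min\{F(t),1-F(t)\}\le3hp(t)$.
\end{lemma}

\begin{proof}
Choose $m$ with $p(t+s)\le p(t)e^{ms}$ for all $s$. If $|m|\ge1/(2h)$, then one of the two tails is at most $2hp(t)$. Otherwise $p\le e^{1/2}p(t)$ on $[t-h,t+h]$. For one choice of sign we have $p(t\pm h)\le e^{-1/2}p(t)$, and log-concavity then gives $p(t\pm s)\le e^{-s/(2h)}p(t)$ for $s\ge h$. The tail on that side is at most $(e^{1/2}+2e^{-1/2})hp(t)<3hp(t)$.
\end{proof}

\begin{lemma}[Isoperimetry]\label{lem:iso}
Let $0<\rho_0\le1$, and let $\varphi:\intK\to[0,1]$ be measurable, with $|\varphi(x)-\varphi(x')|<1/2$ whenever $\rho_x(x'-x)\le\rho_0$. Then every measurable set $A$ satisfies
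\[
\int|\mathbf 1_A-\varphi|\,d\pi\ge\frac{c\rho_0}{\sqrt{\log(2d)}}\,\pi(A)\pi(A^c).
\]
\end{lemma}

\begin{proof}
Assume $0<\pi(A)<1$. Apply Lemma~\ref{lem:needles} to $(\mathbf 1_A-\pi(A))e^{-V}$. (When $d=1$, use the single needle $\intK$.) This writes $\pi$ as a mixture of probability measures $\pi_I\propto e^{-V}\mu_I$ with $\pi_I(A)=\pi(A)$. In particular, almost no $I$ is a point. The guiding function $u$ is an isometry on each $I$, so by Lemma~\ref{lem:lc}(i) the average variance of the needles is at most $\Var_\pi u\le C\log(2d)\opnorm\Sigma$. At least half of the needles, by weight, have variance at most twice this bound. It suffices to prove the inequality for each such $\pi_I$.

\emph{A pointwise bound.} Parametrize the needle by arc length as $x_t=x_0+tv$, with $\norm v_2=1$. Let $p$ and $F$ be the density and distribution function of $\pi_I$, and put $m(t)=\min\{F(t),1-F(t)\}$. The function $-\log p(t)-\beta\phi(x_t)$ is convex. We claim that
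\begin{equation}\label{eq:hazard}
m(t)\,\rho_{x_t}(v)\le C\sqrt{\log(2d)}\,p(t).
\end{equation}
For the Euclidean part of $\rho$, this is Lemma~\ref{lem:lc}(ii). For the other two parts write $x=x_t$. With $h=2/|v|_x$, one of the points $x\pm hv$ lies outside $K$, so Lemma~\ref{lem:tail} gives $m(t)|v|_x\le6p(t)$. If $\sqrt\beta\norm v_{H(x)}\le2|v|_x$, we are done. Otherwise let $h=2/(\sqrt\beta\norm v_{H(x)})<1/|v|_x$. On the segment between $x-hv$ and $x+hv$ we have $S\preceq2S(x)$, and so $H\succeq H(x)/4$. The second difference of $-\log p$ with step $h$ is therefore at least $\beta h^2\norm v_{H(x)}^2/4=1$. Lemma~\ref{lem:tail} gives $m(t)\sqrt\beta\norm v_{H(x)}\le6p(t)$, which proves Eq.~\eqref{eq:hazard}.

\emph{Separation.} Let
\[
A_1=A\cap\{\varphi\ge3/4\},\qquad A_2=A^c\cap\{\varphi\le1/4\},\qquad A_3=\intK\setminus(A_1\cup A_2).
\]
Suppose that $x_t\in A_1$ and $x_{t'}\in A_2$. By hypothesis, $|t'-t|\,\rho_{x_t}(v)>\rho_0$. For $|s-t|\le\rho_0/\rho_{x_t}(v)$ we have $S(x_s)\preceq2S(x_t)$, and hence $\rho_{x_s}(v)\ge\rho_{x_t}(v)/2$ by Eq.~\eqref{eq:mono}. Thus the integral of $\rho_{x_s}(v)$ between $t$ and $t'$ is at least $\rho_0/2$. The derivative of $\log\frac F{1-F}$ is at least $p/m$, so Eq.~\eqref{eq:hazard} gives
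\[
\Big|\log\frac{F(t')}{1-F(t')}-\log\frac{F(t)}{1-F(t)}\Big|\ge\alpha:=\frac{c\rho_0}{\sqrt{\log(2d)}},
\]
where we may assume $\alpha\le1$. The map $F$ sends $\pi_I$ to Lebesgue measure on $(0,1)$. Lemma~\ref{lem:lc}(iii) therefore gives $\pi_I(A_3)\ge\alpha\,\pi_I(A_1)\pi_I(A_2)$.

If $\pi_I(A_1)\ge\pi(A)/2$ and $\pi_I(A_2)\ge\pi(A^c)/2$, we obtain $\pi_I(A_3)\ge\frac\alpha4\pi(A)\pi(A^c)$. Otherwise $A_3$ contains half of the $\pi_I$-mass of $A$ or of $A^c$, and the same bound holds. Since $|\mathbf 1_A-\varphi|\ge1/4$ on $A_3$, the lemma follows.
\end{proof}

\begin{lemma}[Conductance]\label{lem:conductance}
If $\pi(A)\le1/2$, then
\[
\mathcal Q(A)\ge\frac{c\,\pi(A)}{\kappa\sqrt{N\log(2d)}}-\varepsilon_1.
\]
\end{lemma}

\begin{proof}
Let $q(\tau)=\pi_\tau(A)$. In Lemma~\ref{lem:flow}, discard the pairs in which $r_\tau(x)$ or $r_\tau(y)$ exceeds $2e$. By Lemma~\ref{lem:accept},
\[
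\mathcal Q(A)\ge\frac1{4e}\big(\E[q(1-q)]-\varepsilon_1\big).
\]
Let $\mathcal T=\{\tau:q(\tau)\ge1/2\}$ and $\varphi(x)=p_x(\mathcal T)$. Conditioning first on $\tau$ and then on $X$, we find
\[
2\,\E[q(1-q)]\ge\E\min\{q,1-q\}=\Pr[\mathbf 1_A(X)\ne\mathbf 1_{\mathcal T}(\tau)]=\int|\mathbf 1_A-\varphi|\,d\pi.
\]
By Lemma~\ref{lem:overlap}, the function $\varphi$ satisfies the hypothesis of Lemma~\ref{lem:iso} with $\rho_0=1/(2\kappa\sqrt N)$. This completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:intro-cold}}\label{sec:cold}

\subsection{Main theorem}

We cool along the measures $\nu_\beta\propto e^{-\beta D}\mathbf 1_{\intK}$, where
\[
D(x)=\phi(x)-\phi(x_\circ)-\nabla\phi(x_\circ)^\top(x-x_\circ)\ge0.
\]
Theorem~\ref{thm:main} applies to $\nu_\beta$ with $f=0$ and $\Delta=0$. Put
\[
\beta_0=512d^3,\qquad\beta_1=\frac1{n(\chi+\log(2d))}.
\]

\begin{theorem}[Formal version of Theorem~\ref{thm:intro-cold}]\label{thm:cold}
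Suppose that $x_\circ,r,R,L,\theta$ are given, and let $0<\delta\le1/2$.
\begin{enumerate}[label=(\roman*)]
\item On any spectrahedron, one can sample from $\pi\propto e^{-f-\theta^\top x}\mathbf 1_K$ to total-variation error $\delta$ with $\Ot(d^{3/2}+\sqrt d\,L^2R^2)$ steps of walks of Definition~\ref{def:walk}.
\item On a polytope, one can sample from the uniform distribution to error $\delta$ with $\Ot(\sqrt{nd})$ such steps and $\Ot(\sqrt n)$ Newton steps for $\phi$.
\end{enumerate}
\end{theorem}

\begin{proof}
We pass through a sequence of targets, each of which is $O(1)$-warm for the next. At each target we apply Theorem~\ref{thm:main} with error $\delta$ divided by the length of the sequence. Markov kernels do not increase total variation, so these errors add up to at most $\delta$.

\emph{Part (i).} Begin with the warm start for $\nu_{\beta_0}$ from Lemma~\ref{lem:ends}. Decrease $\beta$ from $\beta_0$ to $\beta_1$ by factors of $1-1/(2\sqrt d)$, and then pass to the uniform distribution. Next use the potentials $t(f+\theta^\top x)$, starting from $t=1/(1+2(L+\norm\theta_2)R)$, for which the uniform distribution is $e$-warm. Increase $t$ to $1$ by factors of $1+1/(2\sqrt d)$. Lemmas~\ref{lem:temp} and~\ref{lem:ends} give the required warmness. There are $\Ot(\sqrt d)$ targets, and with the rule of Lemma~\ref{lem:weights} each takes $\Ot(d+L^2R^2)$ steps.

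\emph{Part (ii).} Standard path following~\cite{nn94} (see also~\cite{gsty26}) finds a point with Newton decrement at most $1/(4n)$ in $O(\sqrt n\log(2nR/r))$ Newton steps. Replace $x_\circ$ by this point. By Lemma~\ref{lem:center}, we may take $\chi=n+1$, and Lemma~\ref{lem:temp} applies at $\beta$ with
\[
k=\min\{d,\,1+6n\beta\}.
\]
Thus halving $\beta$ requires $O(\sqrt k)$ targets. Note that $n\ge d$.

When $\beta\ge1/d$, use the $(0,1)$-admissible rule $g_U=H_U$, for which $N=1/\beta+\sqrt d$. Then
\[
\sqrt k\,N\le\sqrt{7n/\beta}+d=O(\sqrt{nd}).
\]
When $\beta<1/d$, use the rule of Lemma~\ref{lem:weights}, for which $N=7d$. Then $\sqrt k\,N\le7d\sqrt{7n/d}=O(\sqrt{nd})$. There are $O(\log(nd))$ halvings between $\beta_0$ and $\beta_1$, and the last passage to the uniform distribution takes $\Ot(d)$ steps.
\end{proof}

\subsection{The cooling schedule}

The first lemma is standard in simulated annealing (compare~\cite{lv06}), and we include its short proof.

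\begin{lemma}[Changing the temperature]\label{lem:temp}
Let $h$ be convex and bounded below on $\intK$, and let $\mu_t\propto e^{-th}\mathbf 1_{\intK}$ for $t>0$.
\begin{enumerate}[label=(\roman*)]
\item We have $t^2\Var_{\mu_t}h\le d$. If $h\ge h(x_\circ)=0$, then also $t\,\E_{\mu_t}h\le d$.
\item Suppose that $k\ge1$ and that $s^2\Var_{\mu_s}h\le k$ for all $s\in[t/2,3t/2]$. If $|t'-t|\le t/(2\sqrt k)$, then $\mu_t$ is $e$-warm for $\mu_{t'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $h=+\infty$ outside $\intK$, and let $Z(t)=\int e^{-th}$. Then $(\log Z)'=-\E_{\mu_t}h$ and $(\log Z)''=\Var_{\mu_t}h$. Moreover,
\[
t^dZ(t)=\int\exp\big(-t\,h(x_\circ+y/t)\big)\,dy.
\]
The function $t\,h(x_\circ+y/t)$ is jointly convex in $(t,y)$, so $t^dZ(t)$ is log-concave by Pr\'ekopa's theorem. If $h(x_\circ)=0$, the same function is nonincreasing in $t$, so $t^dZ(t)$ is nondecreasing. These two facts give (i). For (ii),
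\[
\log\int\Big(\frac{d\mu_t}{d\mu_{t'}}\Big)^2d\mu_{t'}=\log\frac{Z(2t-t')Z(t')}{Z(t)^2}\le(t'-t)^2\,\frac{4k}{t^2}\le1.\qedhere
\]
\end{proof}

\begin{lemma}[The two ends]\label{lem:ends}
The Gaussian $N(x_\circ,(\beta_0H(x_\circ))^{-1})$, conditioned on the ellipsoid
\[
\mathcal D=\{x:\beta_0\norm{x-x_\circ}_{H(x_\circ)}^2\le8d\},
\]
is $12$-warm for $\nu_{\beta_0}$. The measure $\nu_{\beta_1}$ is $2e$-warm for the uniform distribution.
\end{lemma}

\begin{proof}
Let $\lambda_i$ be the eigenvalues of $\cA_{S_\circ}(x-x_\circ)$. Then
\[
D(x)=\sum_i\big(\lambda_i-\log(1+\lambda_i)\big),\qquad\norm{x-x_\circ}_{H(x_\circ)}^2=\sum_i\lambda_i^2.
\]
On $\mathcal D$ we have $|\lambda_i|\le1/8$, so $\mathcal D\subset\intK$ and
\[
\Big|\beta_0D(x)-\frac{\beta_0}2\sum_i\lambda_i^2\Big|\le\beta_0\Big(\sum_i\lambda_i^2\Big)^{3/2}\le1.
\]
In particular, $\beta_0D\ge3d$ on the boundary of $\mathcal D$, and by convexity also outside $\mathcal D$. Lemma~\ref{lem:temp}(i) and Markov's inequality give $\nu_{\beta_0}(\mathcal D)\ge2/3$. The density ratio is therefore at most $\frac32e^2<12$.

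By Lemma~\ref{lem:slack}, a uniform point satisfies $\frac1{2d}S_\circ\preceq S(x)\preceq\chi S_\circ$ with probability at least $1/2$. At such a point $\beta_1D\le1$. Hence the average of $e^{-\beta_1D}$ over $K$ is at least $1/(2e)$. Since $e^{-\beta_1D}\le1$, the second claim follows.
\end{proof}

The Gaussian gives $\mathcal D$ mass at least $7/8$, so the initial law is sampled by rejection.

\begin{lemma}[Variance near the analytic center]\label{lem:center}
Suppose that $\norm{\nabla\phi(x_\circ)}_{H(x_\circ)^{-1}}\le1/(4n)$. Then $S(x)\preceq(n+1)S_\circ$ on $K$, and $\beta^2\Var_{\nu_\beta}D\le4n\beta$ for every $\beta>0$.
\end{lemma}

\begin{proof}
For $x\in K$, let $\lambda_i\ge-1$ be as in the previous proof, and put $\ell(x)=\sum_i\lambda_i=-\nabla\phi(x_\circ)^\top(x-x_\circ)$. The hypothesis gives
\[
|\ell(x)|\le\frac1{4n}\sum_i|\lambda_i|\le\frac{|\ell(x)|+2n}{4n},
\]
so $|\ell|\le1$ on $K$. Hence $\sum_i(1+\lambda_i)\le n+1$, which proves the first claim.

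We have $|\nabla\phi(x)^\top u|=|\tr\cA_{S(x)}(u)|\le\sqrt n\norm u_{H(x)}$. The Brascamp--Lieb inequality therefore gives $\Var_{\nu_\beta}\phi\le n/\beta$. Since $D=\phi+\ell-\phi(x_\circ)$, we get $\beta^2\Var_{\nu_\beta}D\le2n\beta+2\beta^2$, which suffices for $\beta\le n$. For $\beta>n$, use Lemma~\ref{lem:temp}(i) and $d\le n^2$.
\end{proof}

The first claim holds for every spectrahedron. Thus a single centering computation removes $R/r$ from the bound of Theorem~\ref{thm:main}.

\section{Proof of Theorem~\ref{thm:intro-lower}}\label{sec:lower}

For $\lambda\ge1$, call a chain \emph{$\lambda$-local} if its stationary trajectory satisfies $\Pr[\,|X_1-X_0|_{X_0}>\lambda\,]\le1/d$. This property depends only on $K$ and not on its description.

A Dikin walk with proposal $N(x,\frac1dG(x)^{-1})$ is $3$-local whenever the unit ellipsoid of $G(x)$ around $x$ lies in $K$. Indeed, in that case $|u|_x\le\norm u_{G(x)}$, and a standard Gaussian vector has length more than $3\sqrt d$ with probability at most $e^{-2d}$.

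The walk of Theorem~\ref{thm:main} is $1$-local. Given $\tau$, its last step preserves $\pi_\tau$, so $(X_0,\tau)$ and $(X_1,\tau)$ have the same law. By Eq.~\eqref{eq:eps0}, both pairs are good except with probability $2\varepsilon_0\le1/d$. When both are good, $|X_1-X_0|_{X_0}\le2\opnorm{\cA_{U_\kappa}(X_1-X_0)}\le1/2$.

We use the arrow spectrahedron, which also appears in~\cite{sz26}. Here $S(x)=\left(\begin{smallmatrix}1&x^\top\\x&I_d\end{smallmatrix}\right)$, and $K$ is the Euclidean unit ball.

\begin{theorem}[Formal version of Theorem~\ref{thm:intro-lower}]\label{thm:lower}
Let $P$ be a $\lambda$-local chain that is reversible with respect to the uniform distribution $\pi$ on the unit ball. There is a law $\mu$ with $d\mu/d\pi\le2$ such that $\dtv(\mu P^t,\pi)\ge1/4$ for all $t\le10^{-5}d/\lambda^2$.
\end{theorem}

\begin{proof}
Let $(X_t)$ be stationary. If $|u|_x\le\lambda$, then $x\pm u/\lambda\in K$, and the parallelogram law gives $\norm u_2^2\le\lambda^2(1-\norm x_2^2)$. Since $\E[1-\norm{X_0}_2^2]=2/(d+2)$,
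\[
\E\norm{X_1-X_0}_2^2\le\frac{2\lambda^2}{d+2}+\frac4d\le\frac{6\lambda^2}d.
\]
Hence some coordinate function $F(x)=x_i$ satisfies $\E(F(X_1)-F(X_0))^2\le6\lambda^2/d^2$. By the spectral theorem and the inequality $1-s^t\le t(1-s)$ on $[-1,1]$,
\[
\E(F(X_t)-F(X_0))^2=2\langle F,(I-P^t)F\rangle_\pi\le\frac{6t\lambda^2}{d^2}.
\]
The variable $F(X_0)$ is log-concave with variance $1/(d+2)$, so its density is at most $\sqrt{d+2}$~\cite[Lemma~5.5]{lv07}. Let $h=1/(16\sqrt{d+2})$, and let $\mu$ be $\pi$ conditioned on $F>0$. For the stated range of $t$,
\[
\mu P^t(F\le0)\le2\Pr[0<F(X_0)\le h]+2\Pr[|F(X_t)-F(X_0)|>h]\le\frac18+\frac{12t\lambda^2}{d^2h^2}\le\frac14.
\]
On the other hand, $\pi(F\le0)=1/2$.
\end{proof}

\appendix
\section{Arithmetic complexity}\label{sec:cost}

We work in exact arithmetic, as in~\cite{sz26}, with unit cost for scalar operations and for Gaussian and uniform variates. We write $\omega$ for the exponent of matrix multiplication. For spectrahedra we also charge $\Ot(n^\omega)$ for the spectral decomposition of a symmetric $n\times n$ matrix. Polytopes need no such operation. We make no claim about bit complexity.

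\begin{corollary}[Cost of a step]
With the parameters of Theorem~\ref{thm:main} and the rule of Lemma~\ref{lem:weights}, a step uses one new value of $f$. It takes $\Ot(nd^{\omega-1})$ operations on a polytope and $\Ot(dn^\omega+n^2d^{\omega-1})$ operations on a spectrahedron. The polytope bound also holds for the rule $g_U=H_U$.
\end{corollary}

\begin{proof}
A step has $\kappa$ rounds, and each round runs $O(\log(2n))$ iterations of Lemma~\ref{lem:weights}. On a polytope all $n\times n$ matrices are diagonal, and an iteration is one leverage-score computation for an $n\times d$ matrix. This costs $O(nd^{\omega-1})$, as does forming $H_U$.

On a spectrahedron, the matrices $\cA_U(e_i)$ and $W_t\cA_U(e_i)$ cost $\Ot(dn^\omega)$. Since $d\le n^2$, forming $G_t$ from them costs $O(n^2d^{\omega-1})$. By Eq.~\eqref{eq:psi}, any $G_t$-orthonormal basis may be used to compute $\Psi_U(G_t)$. We pass to such a basis by a Cholesky factorization in $O(n^2d^{\omega-1})$ operations, and we sum the $d$ squares in $O(dn^\omega)$ operations. The update of $W_t$ needs two spectral decompositions.

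In both cases, computing $S$, $\phi$, $\nabla\phi$, and $H_U$, drawing the Gaussian vectors, and testing feasibility fit within the same bounds. The value of $f$ at the current point is stored, so only $f(y)$ is new.
\end{proof}

\end{document}
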